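\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\eb{\varepsilon}
\def\Dt{\partial_t}
\def\divv{\operatorname{div}}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\wto{\rightharpoonup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Non-uniqueness for the Brinkman--Forchheimer equations]
{Non-uniqueness for the convective Brinkman--Forchheimer equations with at most cubic nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brinkman--Forchheimer equations, critical damping, non-uniqueness, hyperbolic self-similar solutions, shadowing}
\subjclass{35Q35, 35A02, 35C06, 76E09}

\begin{document}

\begin{abstract}
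We show that energy solutions of the 3D convective Brinkman--Forchheimer equations are not unique if the damping grows slower than cubically, or cubically with a small coefficient. This holds in every bounded $C^2$ domain, for every time-independent square integrable force (zero included) and for a dense set of initial data. It gives a negative answer to a question of Kalantarov and Zelik. The damping need not be homogeneous or isotropic. For the proof we construct, without computer assistance, a discretely self-similar Navier--Stokes flow which is both unstable and hyperbolic, and we shadow it in the energy class.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the convective Brinkman--Forchheimer (CBF) equations
\begin{equation}\label{cbf}
\begin{cases}
\Dt u+(u,\nabla)u-\Delta u+f(u)+\nabla p=g,\quad \divv u=0,\\
u|_{\partial\Omega}=0,\quad u|_{t=0}=u_0
\end{cases}
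\end{equation}
in a bounded domain $\Omega\subset\R^3$ of class $C^2$. The unknowns are the velocity $u$ and the pressure $p$, and the force $g\in L^2(\Omega)$ does not depend on time.

The system models fast flows through a porous medium. The usual drag is
\begin{equation}\label{model}
f(u)=au+b|u|^{r-1}u,\qquad a\in\R,\quad b>0,\quad r\ge1,
\end{equation}
and $r=2$ is Forchheimer's law. Following Kalantarov and Zelik \cite{KZ}, we admit any $f\in C^1(\R^3,\R^3)$ such that, for some $r\ge1$ and $K,\kappa,C>0$,
\begin{equation}\label{fcond}
f'(u)v\cdot v\ge(-K+\kappa|u|^{r-1})|v|^2,\qquad |f'(u)|\le C(1+|u|^{r-1}).
\end{equation}

Weak solutions exist for all $r$, see \cite{CJ}. It is proved in \cite{KZ} that for $r>3$ they are unique, become regular and have a smooth global attractor. At $r=3$ the drag scales like the inertial term, and the uniqueness proof works only for large $\kappa$. Whether uniqueness holds for \emph{every} cubic nonlinearity was left open in \cite[Remark 4.2]{KZ}. Much work has since been devoted to this critical case, see \cite{Zh,HR,FHR,KGM} and the references there. Every weak solution is known to satisfy the energy equality, and for the law \eqref{model} uniqueness is known if $4b\ge1$. To our knowledge, no example of non-uniqueness has been given for any $r>1$.

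Our aim is to show that the answer is negative, and that the exponent $3$ in \cite{KZ} is sharp. We prove that there is an absolute constant $\beta_0>0$ with the following property. \emph{If $f$ satisfies \eqref{fcond} with $1\le r\le3$ and
\begin{equation}\label{small}
\limsup_{|u|\to\infty}\frac{|f(u)|}{|u|^3}<\beta_0,
\end{equation}
then, for every $\Omega$ and $g$, the data $u_0$ for which \eqref{cbf} has a continuum of energy solutions are dense in the energy space.} See Theorem \ref{main}. Condition \eqref{small} is automatic if $r<3$, so Forchheimer's law is covered for all $b$. For $r=3$ all the solutions satisfy the energy equality. The set of such data also contains an open ball in a scaling-critical norm.

The closest earlier results concern the Navier--Stokes equations, $f=0$. Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from an unstable self-similar solution. With a singular force this was done by Albritton, Bru\'e and Colombo \cite{ABC,ABC2}, who used Vishik's vortex \cite{Vi}. Without force, computer-assisted proofs in $\R^3$ are due to Hou, Wang and Yang \cite{HWY} and to Cadiot, Ionescu, Jia and Palasek \cite{CIJP}. Analytic proofs were given by Hou, Qin, Song and Zhang \cite{HQSZ}, with a cascade of elongated swirls, and by Buckmaster, Coiculescu and Li, with an unstable Floquet mode of a swirl-free discretely self-similar flow (we know this work from its description in \cite{CIJP}).

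Instability alone is not enough for our purpose. A cubic drag acts with the same relative strength on all small scales, and under \eqref{fcond} it may destroy both the scaling and the rotational symmetry. It could then push the solution away from the unstable flow along a neutral direction. The main tool of this paper is therefore a discretely self-similar Navier--Stokes solution which is unstable and \emph{hyperbolic} with respect to all finite energy perturbations (Theorem \ref{hyp}). As far as we know, this property has not been established for the flows mentioned above, and we use none of those results.

Several ingredients of the construction come from elsewhere. The instability is the long-wave instability of an oscillating shear, cf.\ \cite{MS,DH}. A large amplitude carries it over to the viscous problem, as in \cite{Vi,ABC}. Nested vortex rings appear in \cite{Co} for the Euler equations, and slowly varying extensions of planar flows appear in \cite{CG,HQSZ}. Our spectral perturbation arguments are in the spirit of \cite{Va,KL}.

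We stress two limitations. The constant $\beta_0$ is not computed, so the exact threshold in $b$ at $r=3$ is not determined. Our data are unbounded, so nothing is claimed about the regularity of solutions with smooth data.

The plan is as follows. Section \ref{s2} contains the linear estimates. The hyperbolic solution is built in Section \ref{s3}, and non-uniqueness for \eqref{cbf} is derived in Section \ref{s4}. The instability of the underlying planar vortex is proved in the Appendix.

\section{Linear estimates}\label{s2}

We first fix the notation. The norm and the inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $x=(x',z)\in\R^2\times\R$, $\rho=|x'|$ and $x^\perp=(-x_2,x_1,0)$. Let $\Pi$ be the Helmholtz--Leray projector in $L^2(\R^3)$ and $\mathcal H$ its range. Spaces are complexified when spectra are discussed. For $s>0$ put $(R_sw)(x)=s^{1/2}w(s^{1/2}x)$. In $\R^3$,
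\begin{equation}\label{scal}
\|R_sw\|=s^{-1/4}\|w\|,\qquad \|zR_sw\|=s^{-3/4}\|zw\|,
\end{equation}
while in $L^2(\R^2)$ the map $R_s$ is an isometry. A field $U$ is called \emph{$\lambda$-self-similar}, $\lambda>1$, if $R_\lambda U(\lambda t)=U(t)$ for all $t>0$.

Given a field $U$ with $|U|\le Lt^{-1/2}$, consider the equation
\begin{equation}\label{lin}
\Dt w-\Delta w+\mathcal B(U,w)=h,\qquad \mathcal B(U,w):=\Pi\divv(U\otimes w+w\otimes U).
\end{equation}
On $\mathcal H$ this is the linearized Navier--Stokes system. It is convenient to pose it on the whole of $L^2$. The symbol of $\Pi\divv$ is homogeneous of degree one and smooth away from zero, so it is \emph{globally Lipschitz}. We will use this repeatedly.

For $h=0$ the gradient part $(1-\Pi)w$ solves the heat equation, and
\begin{equation}\label{en}
\frac d{dt}\|w\|^2+\|\nabla w\|^2\le4L^2t^{-1}\|w\|^2 .
\end{equation}
In general, on an interval $[1,\Lambda]$,
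\begin{equation}\label{en2}
\|w\|_{C(L^2)}+\|w\|_{L^2(H^1)}\le C_{\Lambda,L}\big(\|w(1)\|+\|h\|_{L^2(H^{-1})}\big).
\end{equation}
Let $S_U(t,s)$ be the propagator for $h=0$. By the Duhamel series it depends analytically on $U\in L^\infty((s,t)\times\R^3)$. If $U$ is $\lambda$-self-similar, we define the \emph{monodromy operator}
$$
M_U:=R_\lambda S_U(\lambda,1),\qquad\text{so that}\qquad M_U^n=R_{\lambda^n}S_U(\lambda^n,1).
$$

\begin{lemma}\label{comp}
Let $U$ be $\lambda$-self-similar and tend to zero as $|x|\to\infty$, uniformly in $t\in[1,\lambda]$. Then, both in $L^2$ and in $\mathcal H$, the spectrum of $M_U$ in $\{|\mu|>\lambda^{-1/4}\}$ consists of isolated eigenvalues of finite multiplicity. The eigenvectors belong to $\mathcal H$.
\end{lemma}
\begin{proof}
Let $w_j(1)\wto0$. By \eqref{en2} and the Aubin--Lions lemma, the solutions $w_j$ tend to zero in $L^2_{loc}([1,\lambda]\times\R^3)$. Hence $U\otimes w_j\to0$ in $L^2$, and so $w_j(\lambda)-e^{(\lambda-1)\Delta}w_j(1)\to0$. Thus $M_U$ is a compact perturbation of $R_\lambda e^{(\lambda-1)\Delta}$, whose norm is at most $\lambda^{-1/4}$. The gradient part of an eigenvector satisfies the eigenvalue equation for the latter operator, so it vanishes.
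\end{proof}

Our starting point is the planar heat flow
\begin{equation}\label{vortex}
v(t,x')=\Theta(t,\rho)x^\perp:=e^{t\Delta}\big(\rho^{-2}\cos(N\log\rho)\,x^\perp\big).
\end{equation}
It is $\lambda$-self-similar with $\lambda=e^{4\pi/N}$. Every multiple $\alpha v$ solves the Navier--Stokes equations with the pressure $\alpha^2P$, where $P=-\int_\rho^\infty\Theta^2(t,s)s\,ds$. The function $\Theta$ solves the radial heat equation in $\R^4$, and the usual heat kernel estimates give
\begin{equation}\label{symb}
|\Dt^j\nabla^kv|\le C(t+\rho^2)^{-(1+k)/2-j},\qquad|\Dt^j\nabla^kP|\le C(t+\rho^2)^{-1-k/2-j}.
\end{equation}

Let $S^k_\alpha(t,s)$ be the propagator of \eqref{lin} with $U=\alpha v$ on fields of the form $w(x')e^{ikz}$. We regard it as an operator in $L^2(\R^2,\mathbb C^3)$. By self-similarity and the spectral radius formula, the limit
$$
\sigma(\alpha):=\lim_{t\to\infty}\frac{\log\|S^0_\alpha(t,1)\|}{\log t}
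$$
exists. By Theorem \ref{planar} of the Appendix we can \emph{fix $N$ and $\alpha_1>0$ so that $\sigma:=\sigma(\alpha_1)\ge1$}.

The vortex $v$ has infinite energy near the axis at $t=0$. We remove this defect by letting the slice at height $z$ start at the age $\eb^2z^2$:
\begin{equation}\label{B}
B(t,x)=B_{\alpha,\eb}(t,x):=\alpha v(t+\eb^2z^2,x'),\qquad0\le\eb\le1.
\end{equation}
This field is divergence free, axisymmetric and $\lambda$-self-similar. By \eqref{symb}, a derivative of $B$ of order $k$ in $x$ is $O(d^{-1-k})$, where $d^2:=t+\rho^2+\eb^2z^2$. Each $z$-derivative brings an additional factor $\eb$.

\begin{lemma}\label{unif}
There is a constant $C$ such that, for every $\Lambda>1$ and all $0\le\eb\le\eb_0(\Lambda)$:

1) $\|S_B(\Lambda,1)\|\le C\Lambda^{\sigma+1/16}$ if $\alpha=\alpha_1$;

2) $\|S_B(\Lambda,1)\|\le C\Lambda^{1/16}$ on axisymmetric fields, for all $|\alpha|\le\alpha_1+1$.
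\end{lemma}
\begin{proof}
Put $\gamma=\sigma+1/16$ in the first case and $\gamma=1/16$ in the second. In the second case all operators are restricted to axisymmetric fields.

\noindent{\bf Step 1: The wave number $k=0$.} We claim that
$$
\|S^0_\alpha(t,s)\|\le C(t/s)^{\gamma-1/32}.
$$
In the first case this follows from the definition of $\sigma$, self-similarity and \eqref{en}. In the second case write $w=w_\rho e_\rho+w_\theta e_\theta+w_ze_z$. For $k=0$, the component $w_z$ does not contribute to $\divv(v\otimes w+w\otimes v)$. The component $w_\theta$ contributes a radial field, which is a gradient, and $w_\rho$ contributes an azimuthal field. Thus $w_\rho e_\rho+w_ze_z$ solves the heat equation, and $w_\theta e_\theta$ solves it with a source $\divv F$, where $\|F(t)\|\le Ct^{-1/2}\|w(s)\|$. Therefore $\|w(t)\|^2\le C(1+\log(t/s))\|w(s)\|^2$.

\noindent{\bf Step 2: All wave numbers.} Fix $\Lambda_0$ with $\|S^0_\alpha(\Lambda_0s,s)\|\le\frac12\Lambda_0^\gamma$ for all $s$. Passing from $0$ to $k$ changes the symbol of $\Delta$ by $k^2$ and the symbol of $\Pi\divv$ by $O(|k|)$. By \eqref{en2} and scaling, there is $\delta>0$ such that $\|S^k_\alpha(\Lambda_0s,s)\|\le\Lambda_0^\gamma$ whenever $k^2s\le\delta$. By \eqref{en}, the norm of a solution does not increase once $k^2t\ge4L^2$. Between these two regimes $t$ changes by a bounded factor, and \eqref{en} applies. Hence
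\begin{equation}\label{allk}
\|S^k_\alpha(t,s)\|\le C(t/s)^\gamma\qquad\text{for all }k\in\R,\ t\ge s>0.
\end{equation}
For $\eb=0$ this proves the lemma, by the Plancherel theorem in $z$.

\noindent{\bf Step 3: Freezing the coefficients.} For $\zeta\in\R$ let $B^\zeta=\alpha v(t+\eb^2\zeta^2,x')$. A forward shift of time only decreases the ratio $t/s$, so \eqref{allk} gives $\|S_{B^\zeta}(\Lambda,1)\|\le C\Lambda^\gamma$. Take $\phi\in C_0^\infty(\R)$ with $\|\phi\|=1$ and put $\phi_\zeta(z)=\eb^{1/4}\phi(\eb^{1/2}(z-\zeta))$. Then $\int\|\phi_\zeta w\|^2d\zeta=\|w\|^2$.

If $w(t)=S_B(t,1)w(1)$, then $\phi_\zeta w$ solves \eqref{lin} with $U=B^\zeta$ and
$$
h_\zeta=-[\Delta,\phi_\zeta]w+[\Pi\divv,\phi_\zeta](B\otimes w+w\otimes B)+\mathcal B(B^\zeta-B,\phi_\zeta w).
$$
On the support of $\phi_\zeta$ we have $|B^\zeta-B|\le C\eb^{1/2}$. The Plancherel theorem in $(x,\zeta)$ and the Lipschitz property of the symbol give
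$$
\int\|[\Pi\divv,\phi_\zeta]F\|^2d\zeta\le C\|\phi_0'\|^2\|F\|^2\le C\eb\|F\|^2 .
$$
The first commutator is estimated directly, and altogether $\int\|h_\zeta\|^2_{H^{-1}}d\zeta\le C\eb\|w\|^2$. We apply \eqref{en2} for each $\zeta$ and take the $L^2$-norm in $\zeta$. This yields
$$
\|w(\Lambda)\|\le(C\Lambda^\gamma+C_\Lambda\eb^{1/2})\|w(1)\|,
$$
which proves the lemma.
\end{proof}

We will twice need to follow an eigenvalue under a perturbation which is not small in norm. The next lemma is a version of the regular convergence principle of \cite{Va}.

\begin{lemma}\label{reg}
Let $X,Y$ be Hilbert spaces, $D\subset\mathbb C$ a connected open set, and $F_j,F:D\to\mathcal L(X,Y)$ holomorphic. Let $F(\mu)$ be Fredholm of index zero for all $\mu$ and invertible for some $\mu$, so that the set $\Sigma$ where it is not invertible is discrete. Assume that, whenever $\mu_j\to\mu\in D$ and $w_j\wto w$ along a subsequence of indices,

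a) $F_j(\mu_j)w_j\wto F(\mu)w$;

b) if $w=0$ and $F_j(\mu_j)w_j\to0$, then $w_j\to0$.

\noindent Then on each compact subset of $D\setminus\Sigma$ we have $\|F_j(\mu)w\|\ge c_0\|w\|$ for large $j$, with some $c_0>0$. Moreover, every neighborhood of a point of $\Sigma$ contains, for all large $j$, a point where $F_j$ is not invertible.
\end{lemma}
\begin{proof}
If the first claim fails, there are unit vectors $w_j\wto w$ and $\mu_j\to\mu\notin\Sigma$ with $F_j(\mu_j)w_j\to0$. By a) we have $w=0$, which contradicts b).

Suppose that the second claim fails at $\mu_*\in\Sigma$. Along a subsequence, $F_j^{-1}$ is holomorphic on a closed disc centered at $\mu_*$ whose boundary misses $\Sigma$. It is uniformly bounded on the boundary, hence also at $\mu_*$. By a), a weak limit point $w$ of $F_j(\mu_*)^{-1}h$ solves $F(\mu_*)w=h$, for any $h\in Y$. So $F(\mu_*)$ is onto and therefore invertible, a contradiction.
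\end{proof}

\section{A hyperbolic self-similar solution}\label{s3}

We now correct $B$ to an exact solution of the unforced Navier--Stokes equations in $\R^3$ and study its monodromy. The correction is found among axisymmetric fields, where Lemma \ref{unif} gives stability.

\begin{lemma}\label{exact}
For all small $\eb\ge0$ and $|\alpha|<\alpha_1+1$ there is a real $\lambda$-self-similar divergence free field $y\in C((0,\infty),H^3)\cap C^1((0,\infty),H^1)$ such that
$$
\bar u_{\alpha,\eb}:=B_{\alpha,\eb}+y
$$
solves the Navier--Stokes equations. It satisfies $\|y\|_{C([1,\lambda],H^3)}\le C\eb^{1/2}$, is analytic in $\alpha$ in this norm, and vanishes for $\alpha=0$.
\end{lemma}
\begin{proof}
For $\eb=0$ take $y=0$. For $\eb>0$ put $P_\eb=P(t+\eb^2z^2,x')$. Then
$$
\Dt B-\Delta B+(B,\nabla)B+\alpha^2\nabla P_\eb=E:=-\partial_z^2B+\alpha^2\partial_zP_\eb\,e_z .
$$
By \eqref{symb}, for $t\ge1$ the field $E$ and its $x$-derivatives are $O(\eb d^{-3})$. Since $\|d^{-3}\|=C\eb^{-1/2}t^{-3/4}$, we get $\|E\|_{C([1,\lambda],H^2)}\le C\eb^{1/2}$. We have to solve
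\begin{equation}\label{yeq}
\Dt y-\Delta y+\mathcal B(B,y)=-\Pi\divv(y\otimes y)-\Pi E .
\end{equation}

By \eqref{scal} and Lemma \ref{unif}, there is a fixed $n$ such that $\|M_B^n\|\le1/2$ on axisymmetric fields for all small $\eb$. Hence $1-M_B$ has a uniformly bounded inverse there. Let $h\in C([1,\lambda],H^2)$ be axisymmetric and divergence free, and extend it by the rule $h(t)=\lambda R_\lambda h(\lambda t)$. Equation \eqref{lin} with $U=B$ then has exactly one axisymmetric $\lambda$-self-similar solution, determined by
$$
(1-M_B)y(1)=R_\lambda\int_1^\lambda S_B(\lambda,t)h(t)\,dt .
$$
It is divergence free, because its gradient part is a $\lambda$-self-similar $L^2$-solution of the heat equation. The derivatives of $B$ are bounded uniformly in $\eb$, so parabolic smoothing from the preceding period gives
$$
\|y\|_{C([1,\lambda],H^3)}\le C\|h\|_{C([1,\lambda],H^2)}.
$$
Since $H^3$ is an algebra, \eqref{yeq} is solved by a contraction in a ball of radius $C\eb^{1/2}$. The equation is polynomial in $(\alpha,y)$, so the analytic implicit function theorem applies. The regularity of $\Dt y$ follows from \eqref{yeq}.
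\end{proof}

Denote the monodromy operator of $\bar u_{\alpha,\eb}$ by $M_{\alpha,\eb}$.

\begin{lemma}\label{inst}
For all small $\eb>0$, the spectral radius of $M_{\alpha_1,\eb}$ in $L^2(\R^3)$ is greater than one.
\end{lemma}
\begin{proof}
We drop the index $\alpha_1$ and work in the Hilbert space $X=\{w\in L^2:\ zw\in L^2\}$. The weight makes the planar instability an isolated part of the spectrum. Put $\vartheta=\lambda^{\sigma-5/8}>1$.

\noindent{\bf Step 1: A weighted estimate.} The Duhamel series converges in $X$, since $e^{t\Delta}\Pi\divv$ has norm $O(t^{-1/2})$ there for bounded $t$. If $w$ solves \eqref{lin} with $U=\bar u_\eb$ and $h=0$, then $zw$ solves it with
$$
h=-2\partial_zw+[\Pi\divv,z](U\otimes w+w\otimes U).
$$
The commutator is a bounded Fourier multiplier, so $\|h\|_{H^{-1}}\le C\|w\|$ for $t\ge1$. In particular, $M_\eb$ is bounded in $X$ uniformly in $\eb$. By Lemma \ref{exact}, the first estimate of Lemma \ref{unif} remains true with $\bar u_\eb$ in place of $B$. Together with \eqref{scal} it gives
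$$
\|zM_\eb^nw\|\le C\lambda^{n(\sigma-11/16)}\|zw\|+C_n\|w\|,\qquad\eb\le\eb_0(n).
$$
We fix $n$ so large that, for all small $\eb\ge0$,
\begin{equation}\label{LY}
\|zM_\eb^nw\|\le\vartheta^n\|zw\|+C\|w\| .
\end{equation}

\noindent{\bf Step 2: The conditions of Lemma \ref{reg}.} Let $D=\{|\mu|>\vartheta\}$, $F_j(\mu)=\mu-M_{\eb_j}$ and $F(\mu)=\mu-M_0$, where $0\le\eb_j\to0$. Let $w_j\wto w$ in $X$. The corresponding solutions $w_j(t)$ are bounded in $X$ and precompact in $L^2_{loc}([1,\lambda]\times\R^3)$. The coefficients $\bar u_{\eb_j}$ converge to $\alpha_1v$ boundedly and locally uniformly. This gives condition a).

Now let $w=0$. The solutions tend to zero locally, and the weight controls them for large $|z|$. For large $\rho$ we use $|\bar u_\eb|\le C(1+\rho)^{-1}+C\eb^{1/2}$. Hence $\bar u_{\eb_j}\otimes w_j(t)\to0$ in $L^2([1,\lambda]\times\R^3)$, and as in Lemma \ref{comp},
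$$
\limsup\|M_{\eb_j}w_j\|\le\lambda^{-1/4}\limsup\|w_j\| .
$$
If in addition $(\mu_j-M_{\eb_j})w_j\to0$ in $X$ and $\mu_j\to\mu\in D$, it follows that $\|w_j\|\to0$. Since also $(\mu_j^n-M_{\eb_j}^n)w_j\to0$ in $X$, estimate \eqref{LY} gives $\|zw_j\|\to0$. This is condition b).

For $\eb_j\equiv0$, condition b) says that $F(\mu)$ has closed range and finite-dimensional kernel. The set $D$ is connected and $F(\mu)$ is invertible for large $\mu$. So the index of $F(\mu)$ is zero throughout $D$.

\noindent{\bf Step 3: Conclusion.} The map $Iw=\int w\,dz$ is bounded from $X$ to $L^2(\R^2)$ and has a bounded right inverse. It is the Fourier transform in $z$ at $k=0$, so
$$
IM_0^j=\lambda^{-j/2}R_{\lambda^j}S^0_{\alpha_1}(\lambda^j,1)I,\qquad j\ge1 .
$$
Hence the spectral radius of $M_0$ in $X$ is at least $\lambda^{\sigma-1/2}>\vartheta$. By Lemma \ref{reg}, the spectral radius of $M_\eb$ in $X$ exceeds $\vartheta$ for all small $\eb$.

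Let $\mu$ be a point of maximal modulus in this spectrum. There are unit vectors $w_i\in X$ with $(\mu-M_\eb)w_i\to0$ in $X$. By \eqref{LY}, the norms $\|w_i\|$ do not tend to zero. Thus $\mu$ belongs to the spectrum of $M_\eb$ in $L^2$ as well.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{hyp}
There are $\alpha,\eb>0$ such that the $\lambda$-self-similar Navier--Stokes solution $\bar u=\bar u_{\alpha,\eb}$ is hyperbolic and unstable. That is, the operator $M_{\bar u}$ in $\mathcal H$ has no spectrum on the unit circle, and its spectral subspace for $\{|\mu|>1\}$ is non-trivial and finite-dimensional.
\end{theorem}
\begin{proof}
Fix $\eb>0$ as in Lemmas \ref{exact} and \ref{inst}. Lemma \ref{comp} applies to the operators $M_{\alpha,\eb}$, which are real and analytic in $\alpha$. Let $s(\alpha)$ be the maximum of $\lambda^{-1/4}$ and the spectral radius of $M_{\alpha,\eb}$ in $\mathcal H$. This function is continuous, $s(0)<1$ and $s(\alpha_1)>1$. Put
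$$
\alpha_*=\sup\{\alpha\in[0,\alpha_1]:\ s(\alpha)<1\}.
$$
Then $0<\alpha_*<\alpha_1$, $s(\alpha_*)=1$, and $s\ge1$ on $[\alpha_*,\alpha_1]$.

For $\alpha$ near $\alpha_*$, let $\mu_1,\dots,\mu_q$ be the eigenvalues, repeated according to multiplicity, which lie on the unit circle when $\alpha=\alpha_*$. The rest of the spectrum stays inside the unit disc. The total Riesz projector of this group is analytic in $\alpha$, see \cite[Ch.~VII]{Ka}. Hence the symmetric function
$$
\mathcal D(\alpha)=\prod_{i,j=1}^q(1-\mu_i\mu_j)
$$
is analytic near $\alpha_*$. It is non-zero where $s(\alpha)<1$, and such points accumulate at $\alpha_*$. So $\mathcal D(\alpha)\ne0$ for all $\alpha$ slightly larger than $\alpha_*$. The group is invariant under complex conjugation, so for these $\alpha$ no $\mu_i$ lies on the unit circle. Since $s(\alpha)\ge1$, at least one of them lies outside it.
\end{proof}

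\section{Non-uniqueness for the convective Brinkman--Forchheimer equations}\label{s4}

Let $H$ and $V=V(\Omega)$ be the closures in $L^2$ and in $H^1$ of the divergence free fields from $C_0^\infty(\Omega)$. Let $e^{tA}$ be the Stokes semigroup in $H$. Elements of $H$ are extended by zero, so that $H\subset\mathcal H$.

\begin{definition}
An \emph{energy solution} of \eqref{cbf} is a function
$$
u\in C_w([0,\infty),H)\cap L^2_{loc}([0,\infty),V)\cap L^{r+1}_{loc}([0,\infty),L^{r+1}(\Omega))
$$
with $u(0)=u_0$ which satisfies the equation against divergence free test functions and obeys, for all $t>0$,
\begin{equation}\label{enin}
\frac12\|u(t)\|^2+\int_0^t\big(\|\nabla u\|^2+(f(u),u)\big)\,ds\le\frac12\|u_0\|^2+\int_0^t(g,u)\,ds .
\end{equation}
\end{definition}

For $r\ge3$ equality holds in \eqref{enin} and $u\in C([0,\infty),H)$, see \cite{KZ,HR,FHR}. So in that case these are exactly the weak solutions of \cite{KZ}. We will use the following result.

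\begin{lemma}[{\cite[Lemma 4.1 and its proof]{KZ}}]\label{kz}
If $f$ satisfies \eqref{fcond} with $r>3$, then \eqref{cbf} has a unique energy solution for every $u_0\in H$. For each $t$, the map $u_0\mapsto u(t)$ is Lipschitz continuous in $H$.
\end{lemma}

In \cite{KZ} the function $f$ is of class $C^2$, but the proof of this lemma uses only \eqref{fcond}.

From now on $\bar u=B+y$ is the solution from Theorem \ref{hyp}. Its initial value is
$$
\bar u_0(x)=\alpha v(\eb^2z^2,x').
$$
This field is azimuthal, smooth away from the origin, and bounded by $C|x|^{-1}$. We place the origin at an arbitrary point of $\Omega$ and take a function $\chi=\chi(|x|)\in C_0^\infty(\Omega)$ equal to one near the origin. Then $\chi B(t)\in V$, and $\chi B(t)\to\chi\bar u_0$ in $H$ as $t\to0$.

\begin{theorem}\label{main}
There are absolute constants $\beta_0,\delta_0>0$ with the following property. Let $f$ satisfy \eqref{fcond} with $1\le r\le3$ and \eqref{small}, let $g\in L^2(\Omega)$, and let
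\begin{equation}\label{data}
u_0=\chi\bar u_0+v_0,\qquad v_0\in H,\qquad\limsup_{t\to0}\,t^{1/4}\|\nabla e^{tA}v_0\|<\delta_0 .
\end{equation}
Then, for every $T>0$, problem \eqref{cbf} has a continuum of energy solutions which are pairwise distinct on $[0,T]$. In particular, this is true for every $u_0$ in the dense subset $\chi\bar u_0+V$ of $H$.
\end{theorem}

The proof is a shadowing argument. Let $\mathcal H=E_+\oplus E_-$ be the real splitting into the unstable and stable subspaces of $M_{\bar u}$, with projectors $P_\pm$. Fix $n$ so large that $\Lambda:=\lambda^n$ and $\mathcal T:=M_{\bar u}^n$ satisfy
\begin{equation}\label{dich}
\|(\mathcal T|_{E_+})^{-1}\|\le\tfrac12,\qquad\|\mathcal T|_{E_-}\|\le\tfrac18,\qquad2\|P_-\|\Lambda^{-1/4}\le\tfrac18 .
\end{equation}
For $t\in[1,\Lambda]$, the field $\bar u$ is bounded in $L^6$ and $\nabla\bar u$ is bounded in $L^2\cap L^\infty$. Moreover, $\nabla\bar u\to0$ uniformly as $|x|\to\infty$.

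The next lemma shows that the linear dynamics governs energy solutions over one period. It allows for a quintic term, which we will add in order to use Lemma \ref{kz}.

\begin{lemma}\label{step}
There are $\eta,\delta>0$, depending only on $\bar u$, such that the following holds. Let $G$ be a bounded $C^2$ domain containing the ball $\{|x|\le1/\delta\}$, let $h\in L^2(G)$, and let $F(u)=F_0(u)+\mu|u|^4u$ satisfy \eqref{fcond} with $r=5$ and
$$
0<\mu\le\delta,\qquad F_0'(u)v\cdot v\ge-\delta|v|^2,\qquad|F_0(u)|\le\delta(|u|+|u|^3).
$$
Let $U\in C^1([1,\Lambda],V(G))$ satisfy, for all $t$ and all $\varphi\in V(G)$,
\begin{equation}\label{appr}
\begin{gathered}
\|\nabla(U-\bar u)\|_{L^2(\R^3)}\le\delta,\\
|(\Dt U+(U,\nabla)U+F(U)-h,\varphi)+(\nabla U,\nabla\varphi)|\le\delta\|\varphi\|_{H^1}.
\end{gathered}
\end{equation}
Let $u$ be an energy solution on $[1,\Lambda]\times G$ of the CBF equations with nonlinearity $F$ and force $h$, and put $w=u-U$. If $\|P_\pm w(1)\|\le\eta$, then
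\begin{equation}\label{cone}
\|P_+R_\Lambda w(\Lambda)-\mathcal TP_+w(1)\|\le\eta,\qquad\|P_-R_\Lambda w(\Lambda)\|\le\eta/2 .
\end{equation}
\end{lemma}
\begin{proof}
Suppose not, and take counterexamples with $\eta_j=j^{-1}$ and $\delta_j=j^{-7}$. Put $W_j=w_j/\eta_j$, so that $\|W_j(1)\|\le2$.

We subtract the equations for $u_j$ and $U_j$ and multiply by $w_j$. This is legitimate, since $w_j\in L^2(V)\cap L^6(L^6)$ and $\Dt w_j$ lies in the dual space. We use \eqref{appr}, the embedding $H^1\subset L^4$ and the inequality
$$
(F(U+w)-F(U))\cdot w\ge-\delta|w|^2+c_0\mu|w|^6 .
$$
The result is
\begin{multline}\label{rel}
\frac12\frac d{dt}\|W_j\|^2+\|\nabla W_j\|^2+c_0\mu_j\eta_j^{-2}\|w_j\|^6_{L^6}\\
\le-((W_j,\nabla)\bar u,W_j)+Cj^{-6}(1+\|W_j\|^2_{H^1}).
\end{multline}
Thus $W_j$ is bounded in $L^\infty(L^2)\cap L^2(H^1)$, hence in $L^{10/3}$ of space-time, and $\mu_j\iint|w_j|^6\le C$. Also $U_j\to\bar u$ in $L^\infty(L^6)$.

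Consider now the equation for $W_j$. The term $\eta_j^{-1}(F_{0,j}(u_j)-F_{0,j}(U_j))$ is $O(\delta_j/\eta_j)$ in $L^{10/9}_{loc}$. The quintic term is $O(\mu_j^{1/6}/\eta_j)=O(j^{-1/6})$ in $L^{6/5}$. The quadratic term $\eta_j\divv(W_j\otimes W_j)$ and the residual of $U_j$ divided by $\eta_j$ also tend to zero. In particular, the functions $(W_j(t),\varphi)$ are equicontinuous for every divergence free $\varphi\in C_0^\infty(\R^3)$.

After passing to a subsequence, $W_j(t)\wto W(t)$ in $\mathcal H$ for every $t$. By the $L^2(H^1)$ bound, $W_j\to W$ in $L^2_{loc}([1,\Lambda]\times\R^3)$. The limit solves the linearized equation, so $R_\Lambda W(\Lambda)=\mathcal TW(1)$. Since $P_+$ has finite rank,
\begin{equation}\label{plus}
P_+R_\Lambda W_j(\Lambda)-\mathcal TP_+W_j(1)\to0 .
\end{equation}

Since $\nabla\bar u$ vanishes at infinity, the time integral of $((W_j,\nabla)\bar u,W_j)$ converges to that of $((W,\nabla)\bar u,W)$. We integrate \eqref{rel}, compare it with the energy equality for $W$ and use the weak lower semicontinuity of the dissipation. This gives
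$$
\limsup\|W_j(\Lambda)-W(\Lambda)\|^2=\limsup\|W_j(\Lambda)\|^2-\|W(\Lambda)\|^2\le4 .
$$
As $\|P_-W(1)\|\le1$, it follows from \eqref{scal} and \eqref{dich} that
$$
\limsup\|P_-R_\Lambda W_j(\Lambda)\|\le\|\mathcal TP_-W(1)\|+2\|P_-\|\Lambda^{-1/4}\le\tfrac14 .
$$
This and \eqref{plus} show that \eqref{cone} holds for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We absorb $f(0)$ into $g$. Then $f(0)=0$ and $|f(u)|\le C_f|u|+\beta_0|u|^3$. Put $t_k=\Lambda^{-k}$.

\noindent{\bf Step 1: An approximate solution.} There is a smooth divergence free $\lambda$-self-similar field $y^\sharp$, supported in a set $\{|x|\le C\sqrt t\}$, with
$$
\|y^\sharp-y\|_{C^1([1,\Lambda],H^1)}\le\delta_0 .
$$
Indeed, take $\psi\in C_0^\infty(0,\infty)$ with $\sum_{i\in\mathbb Z}\psi(\lambda^it)=1$. Approximate $\psi y$ in $C^1(H^1)$ by a smooth compactly supported divergence free field, and sum its rescaled copies. For small $t$ put
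$$
\tilde u(t)=\chi B(t)+y^\sharp(t)+e^{tA}v_0\in V .
$$
Since $\|y^\sharp(t)\|\le Ct^{1/4}$, we have $\tilde u(t)\to u_0$ in $H$ as $t\to0$.

For an integer $l$, consider problem \eqref{cbf} with the nonlinearity
\begin{equation}\label{fl}
f_l(u)=f(u)+t_l^2|u|^4u,
\end{equation}
to which Lemma \ref{kz} applies. Let $s=t_k$ with $k\le l$, and write $u^s(t)=R_su(st)$. This scaling leaves $\bar u$ and $y^\sharp$ unchanged. It turns the problem on $[t_k,t_{k-1}]\times\Omega$ into the CBF equations on $[1,\Lambda]\times G$, with
$$
G=s^{-1/2}\Omega,\quad F_0(u)=s^{3/2}f(s^{-1/2}u),\quad\mu=t_l^2/s\le s,\quad\|h\|=s^{3/4}\|g\| .
$$
Here $F_0'\ge-Ks$ and $|F_0(u)|\le C_fs|u|+\beta_0|u|^3$.

We check \eqref{appr} for $U=\tilde u^s$. Below, $C$ is an absolute constant, $\delta_0\le1$, and $o(1)$ refers to $k\to\infty$, uniformly in $l\ge k$. We have
$$
e:=U-\bar u=-((1-\chi)B)^s+(y^\sharp-y)+(e^{tA}v_0)^s .
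$$
The gradient of the first term is $O(s^{1/4})$ in $L^2$, and $\Dt-\Delta$ applied to it is $O(s^{3/4})$ in $L^2$. The last term solves the Stokes equation in $G$, and its gradient has norm at most $\delta_0$ for large $k$, by \eqref{data}. Therefore
$$
\|\nabla e\|\le C\delta_0+o(1),\qquad|(\Dt e,\varphi)+(\nabla e,\nabla\varphi)|\le(C\delta_0+o(1))\|\varphi\|_{H^1}.
$$
By the Sobolev inequality and the bound $\|U\|=O(s^{-1/4})$,
\begin{gather*}
\|(U,\nabla)U-(\bar u,\nabla)\bar u\|_{L^{3/2}}\le C\delta_0+o(1),\\
\|F_0(U)\|\le C_fs\|U\|+\beta_0\|U\|^3_{L^6}\le C\beta_0+o(1),\qquad\mu\||U|^5\|_{L^{6/5}}=o(1).
\end{gather*}
Recall that $\bar u$ solves the Navier--Stokes equations. We fix the absolute constants $\beta_0$ and $\delta_0$ so small that all hypotheses of Lemma \ref{step} on $G$, $F$ and $U$ hold for $k_0<k\le l$, provided $k_0$ is large. We also require $t_{k_0}<T$.

\noindent{\bf Step 2: Shooting.} By density, there is a linear map $J$ from $E_+$ into the divergence free fields of $C_0^\infty(\R^3)$ such that
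$$
P_+J=1,\qquad\|P_-J\|\le(4+2\|\mathcal T\|)^{-1}.
$$
Increasing $k_0$, we may assume that all fields in its range are supported in $t_{k_0}^{-1/2}\Omega$ and in all further dilations $t_k^{-1/2}\Omega$, $k>k_0$. Let $\mathcal K=\{\xi\in E_+:\|\xi\|\le\eta\}$, and fix $\xi\in\mathcal K$ and $l>k_0$. We claim that the problem with nonlinearity \eqref{fl} has a solution $u_l$ on $[t_l,\infty)$ such that
\begin{equation}\label{shoot}
\|(u_l-\tilde u)(t_l)\|\le Ct_l^{1/4},\qquad P_+R_{t_{k_0}}(u_l-\tilde u)(t_{k_0})=\xi .
\end{equation}

Take $(\xi_{k_0+1},\dots,\xi_l)\in\mathcal K^{l-k_0}$ and put $\xi_{k_0}=\xi$ and $w_l=J\xi_l$. Suppose that $w_k$ has been defined for some $k>k_0$, with $P_+w_k=\xi_k$ and $\|P_-w_k\|\le\eta$. Solve the problem on $[t_k,t_{k-1}]$ with $u(t_k)=\tilde u(t_k)+R_{t_k}^{-1}w_k$, and put
$$
\hat w_{k-1}=R_{t_{k-1}}(u-\tilde u)(t_{k-1}),\quad d_k=\xi_{k-1}-P_+\hat w_{k-1},\quad w_{k-1}=\hat w_{k-1}+Jd_k .
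$$
Then $P_+w_{k-1}=\xi_{k-1}$. By \eqref{cone}, $\|d_k\|\le(2+\|\mathcal T\|)\eta$, and hence $\|P_-w_{k-1}\|\le\eta$. So the construction continues down to $k_0$. Now define
$$
\xi_k'=\xi_k+\mathcal T^{-1}d_k=\mathcal T^{-1}\big(\xi_{k-1}+\mathcal T\xi_k-P_+\hat w_{k-1}\big),\qquad k_0<k\le l .
$$
By \eqref{dich} and \eqref{cone}, $\|\xi_k'\|\le\eta$. By Lemma \ref{kz}, the map $(\xi_k)\mapsto(\xi_k')$ is continuous, so Brouwer's theorem gives a fixed point in $\mathcal K^{l-k_0}$. At this point all the jumps $d_k$ vanish. The pieces therefore form a single solution, which satisfies \eqref{shoot}. We continue it to all later times by Lemma \ref{kz}.

\noindent{\bf Step 3: The limit $l\to\infty$.} By \eqref{shoot}, $u_l(t_l)\to u_0$ in $H$. On bounded time intervals, the energy equality bounds $u_l$ in $L^\infty(H)\cap L^2(V)\cap L^{r+1}(L^{r+1})$, and it bounds $t_l^2\iint|u_l|^6$. Hence the quintic term tends to zero in $L^{6/5}$.

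The usual compactness argument gives a subsequence such that $u_l(t)\wto u^\xi(t)$ for every $t>0$ and $u_l\to u^\xi$ strongly in $L^q$ of space-time for $q<10/3$. Since $r\le3$, we can pass to the limit in $f(u_l)$. Inequality \eqref{enin} follows from lower semicontinuity and Fatou's lemma, because $f(u)\cdot u\ge-K|u|^2$. Thus $u^\xi$ is an energy solution of \eqref{cbf} with the initial value $u_0$.

The second relation in \eqref{shoot} survives the weak limit:
$$
P_+R_{t_{k_0}}(u^\xi-\tilde u)(t_{k_0})=\xi .
$$
So different $\xi\in\mathcal K$ give solutions which differ at the time $t_{k_0}<T$. Since $E_+\ne\{0\}$, there is a continuum of them. Finally, every $v_0\in V$ satisfies \eqref{data}, and the theorem is proved.
\end{proof}

For the standard drag we arrive at the following picture.

\begin{corollary}
Let $f$ be given by \eqref{model}, and let $\Omega$ and $g\in L^2(\Omega)$ be arbitrary.

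1) If $r>3$, or if $r=3$ and $b\ge1/4$, the energy solution is unique for every $u_0\in H$.

2) If $1\le r<3$, or if $r=3$ and $b<\beta_0$, there is a continuum of energy solutions for a dense set of $u_0\in H$.
\end{corollary}
\begin{proof}
The second part is Theorem \ref{main}. The first part is known. For $r>3$ it is Lemma \ref{kz}, and we recall the argument for $r=3$. Given two solutions, put $w=u_1-u_2$ and $m=(u_1+u_2)/2$. Then
$$
(|u_1|^2u_1-|u_2|^2u_2)\cdot w\ge|m|^2|w|^2 .
$$
The inertial terms contribute $|((w,\nabla)m,w)|\le\|\nabla w\|^2+\frac14\||m|w\|^2$ to the energy balance for $w$. The Gronwall inequality gives $w=0$.
\end{proof}

\begin{remark}
If the Laplacian carries a viscosity $\nu$, the substitution $u=\nu u'(\nu t,x)$ replaces the cubic coefficient $b$ by $b\nu$. Thus uniqueness fails for \emph{every} cubic nonlinearity satisfying \eqref{fcond} once the viscosity is small enough.
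\end{remark}

\begin{remark}
The data \eqref{data} contain an open ball for the norm
$$
\|v\|+\sup_{0<t\le1}t^{1/4}\|\nabla e^{tA}v\|
$$
of the scaling-critical space $(H,V)_{1/2,\infty}$. The center $\chi\bar u_0$ belongs to this space, since $\|\chi B(s)-\chi\bar u_0\|\le Cs^{1/4}$ and $\|\nabla(\chi B(s))\|\le Cs^{-1/4}$. So the non-uniqueness persists under small critical perturbations of both the equation and the data.
\end{remark}

\section{Appendix: Instability of the oscillating planar vortex}

Here we prove the property of the vortex \eqref{vortex} which was used in Section \ref{s2}.

\begin{theorem}\label{planar}
There are $N$ and $\gamma_1>0$ such that $\sigma(\alpha)\ge\gamma_1\alpha$ for all large $\alpha$.
\end{theorem}
\begin{proof}
In similarity variables the vortex is periodic in time. For large $N$ the unstable inviscid spectrum is almost independent of the phase. This allows us to build a periodic indefinite Lyapunov functional.

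\noindent{\bf Step 1: The shape of the vortex for large $N$.} Let $\Phi(s,\rho)$ be the solution of $\partial_s\Phi=N^{-2}\Delta\Phi$ in $\R^4$ with the initial value $\rho^{-2+iN}$. By scaling,
\begin{equation}\label{prof}
\Theta(t,\rho)=\frac1{N^2t}\,\Theta_\phi\Big(\frac\rho{N\sqrt t}\Big),\qquad\Theta_\phi:=\Ree\big(e^{i\phi}\Phi(1,\cdot)\big),
\end{equation}
where $\phi=N\log(N\sqrt t)$. We claim that
\begin{equation}\label{env}
\sup_{\rho,\phi}|\Theta_\phi(\rho)-a(\rho)\cos(N\log\rho+\phi)|\le CN^{-1/3},\qquad a(\rho):=\rho^{-2}e^{-1/\rho^2}.
\end{equation}

Let $\Psi=\rho^{-2+iN}G(\tau)$ with $\tau=s/\rho^2$, and put $D=\tau\partial_\tau$. Then
$$
(\partial_s-N^{-2}\Delta)\Psi=\rho^{-4+iN}\big[G'+G+iN^{-1}(2+4D)G-4N^{-2}D(1+D)G\big].
$$
Take $G=e^{-\tau}(1+N^{-1}p_1(\tau)+N^{-2}p_2(\tau))$, where the polynomials $p_1,p_2$ vanish at zero and cancel the terms of order $N^{-1}$ and $N^{-2}$. Then $\Psi$ has the same initial value as $\Phi$, and its residual is at most $CN^{-3}(s+\rho^2)^{-2}$.

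We now apply the Duhamel formula. For $s>1/2$ we use the $L^\infty$-norm of the residual. For $s<1/2$ we use its $L^{3/2}(\R^4)$-norm, which is $O(N^{-3}s^{-2/3})$, and the $L^{3/2}\to L^\infty$ bound $CN^{8/3}$ for the heat operator. This gives $|\Phi(1,\cdot)-\Psi(1,\cdot)|\le CN^{-1/3}$, and \eqref{env} follows.

\noindent{\bf Step 2: The Rayleigh equation and its average.} Let $m\ge2$ be an integer, and let $Z=2\Theta_\phi+\rho\Theta_\phi'$ be the vorticity of $\Theta_\phi x^\perp$. On vorticities $w(\rho)e^{im\theta}$ with $w\in L^2(\rho\,d\rho)$, the linearized Euler operator is
$$
L_\phi w=-im\Theta_\phi w+im\rho^{-1}Z'\psi,\qquad\Delta_m\psi:=\psi''+\rho^{-1}\psi'-m^2\rho^{-2}\psi=w .
$$
In the variable $\xi=\log\rho$ we have $\rho w\in L^2(d\xi)$ and $((\partial_\xi+1)^2-m^2)(\psi/\rho)=\rho w$. So $\psi/\rho\in H^2(d\xi)$. Since $\rho Z'\to0$ as $\xi\to\pm\infty$, the operator $L_\phi$ is the sum of a bounded skew-adjoint operator and a compact one. It is norm continuous and periodic in $\phi$. Its spectrum in the open right half-plane consists of isolated eigenvalues of finite multiplicity.

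Write such an eigenvalue as $-imc$ with $\Imm c>0$. Put $q=\Theta_\phi-c$ and $\psi=\rho q\eta$. The eigenvalue equation $q\Delta_m\psi=Z'\psi/\rho$ becomes
$$
(\rho^3q^2\eta')'=(m^2-1)\rho q^2\eta .
$$
In terms of $Y=(\eta,q^2\partial_\xi\eta)$, the number $-imc$ is an eigenvalue if and only if the operator
$$
F_{N,\phi}(c)=\partial_\xi-\begin{pmatrix}0&q^{-2}\\(m^2-1)q^2&-2\end{pmatrix}:\ H^1(\R,\mathbb C^2)\to L^2(\R,\mathbb C^2)
$$
has a non-trivial kernel. No derivatives of $\Theta_\phi$ occur here. Let $F(c)$ be the same operator with $q^{\pm2}$ replaced by the means
$$
\frac1{2\pi}\int_0^{2\pi}(a(\rho)\cos\varphi-c)^{\pm2}\,d\varphi .
$$

For $q\equiv-c$ the matrix is constant, with eigenvalues $-1\pm m\ne0$. The corresponding operator $F_\infty(c)$ is invertible. By \eqref{env}, locally uniformly in $\{\Imm c>0\}$, the coefficients of $F_{N,\phi}(c)-F_\infty(c)$ are $O(a(\rho))+O(N^{-1/3})$. Those of $F(c)-F_\infty(c)$ are $O(a(\rho))$. The function $a$ decays exponentially as $\xi\to\pm\infty$. Hence $F(c)$, and $F_{N,\phi}(c)$ for large $N$, are Fredholm of index zero. If $|c|\ge C_m$ they are invertible, because after dividing $Y_2$ by $c^2$ they are small perturbations of a fixed invertible operator.

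Let $N_j\to\infty$ and let $\phi_j$ be arbitrary. The coefficients of $F_j=F_{N_j,\phi_j}$ converge weakly-$*$ to those of $F$, and weak convergence in $H^1(\R)$ implies locally uniform convergence. So condition a) of Lemma \ref{reg} holds in $\{\Imm c>0\}$. If $Y_j\wto0$, then $(F_j(c_j)-F_\infty(c_j))Y_j\to0$, which gives condition b).

It remains to find a point where $F$ is not invertible. For $c=is$ with $s>0$, the means of $q^2$ and $q^{-2}$ are
$$
a^2/2-s^2\qquad\text{and}\qquad-1/p_s,\quad p_s:=s^{-1}(s^2+a^2)^{3/2}.
$$
Thus $F(is)Y=0$ is equivalent to
$$
\mathcal S_s\eta:=-\rho^{-2}\partial_\xi(\rho^2p_s\partial_\xi\eta)+(m^2-1)(s^2-a^2/2)\eta=0 .
$$
The operator $\mathcal S_s$ is self-adjoint in $L^2(\rho^2d\xi)$, with essential spectrum $[m^2s^2,\infty)$. Let $a_*=\max a$. For $s=a_*$ the operator is strictly positive. For $s=a_*/2$ the potential is negative near the maximum point of $a$. We \emph{fix $m$} so large that a test function supported there makes the quadratic form negative.

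The bottom of the spectrum is continuous in $s$, so zero is an eigenvalue of $\mathcal S_{s_*}$ for some $s_*\in(a_*/2,a_*)$. At each end, the solutions of the differential equation behave like $\rho^{-1\pm m}$. The eigenfunction must therefore behave like $\rho^{m-1}$ at zero and like $\rho^{-m-1}$ at infinity. Hence $Y\in H^1(\R)$, and $F(is_*)$ is not invertible.

The set where $F$ is not invertible is discrete, so it misses some line $\{\Imm c=\gamma\}$ with $0<\gamma<s_*$. Put $\gamma_0=m\gamma$. By Lemma \ref{reg} we can \emph{fix $N$} so large that, for every $\phi$, the operator $L_\phi$ has no spectrum on the line $\{\Ree\mu=\gamma_0\}$ and has an eigenvalue to the right of it.

\noindent{\bf Step 3: An indefinite Lyapunov form.} We use the classical construction, cf.\ \cite{DK}. Fix $\phi$ and put $\mathcal L=L_\phi-\gamma_0$. Let $\Pi_\pm$ be the spectral projectors of $\mathcal L$ for the right and left half-planes; $\Pi_+$ has finite rank. Define
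$$
Q=2\gamma_0\int_0^\infty\big[(e^{-t\mathcal L}\Pi_+)^*e^{-t\mathcal L}\Pi_+-(e^{t\mathcal L}\Pi_-)^*e^{t\mathcal L}\Pi_-\big]\,dt .
$$
The integral converges in norm, and
$$
Q\mathcal L+\mathcal L^*Q=2\gamma_0(\Pi_+^*\Pi_++\Pi_-^*\Pi_-)\ge\gamma_0 .
$$
Modulo compact operators, $e^{t\mathcal L}\Pi_-$ equals $e^{-\gamma_0t}$ times a unitary operator. Hence $Q+1$ is compact.

We replace $Q+1$ by a nearby self-adjoint finite rank operator with range in $C_0^\infty(0,\infty)$. The inequality then persists, with $\gamma_0/2$ on the right, for all nearby values of $\phi$. It is linear in $Q$, so we may use a partition of unity on the circle. We obtain a smooth periodic family $Q_\phi=-1+K_\phi$ such that
\begin{equation}\label{lyap}
2\Ree(Q_\phi L_\phi w,w)\ge2\gamma_0(Q_\phi w,w)+\tfrac12\gamma_0\|w\|^2 .
\end{equation}
Here the $K_\phi$ are self-adjoint, with ranges in a fixed finite-dimensional subspace of $C_0^\infty(0,\infty)$. Inserting into \eqref{lyap} an eigenvector whose eigenvalue has real part greater than $\gamma_0$, we see that each $Q_\phi$ has a positive direction.

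\noindent{\bf Step 4: Growth for the viscous problem.} Consider a planar divergence free solution $W$ of \eqref{lin}, with $U=\alpha v$, $k=0$ and $h=0$, whose vorticity has the form
$$
\omega=t^{-1/2}w\big(\tau,\rho/(N\sqrt t)\big)e^{im\theta},\qquad\tau=\log t .
$$
The norm $\|\omega(t)\|$ is a constant multiple of $\|w(\tau)\|$. By \eqref{prof},
$$
\partial_\tau w=\alpha N^{-2}L_{\phi(\tau)}w+\mathcal Nw,\qquad\mathcal N:=N^{-2}\Delta_m+\tfrac12(\rho\partial_\rho+1),
$$
where $\phi(\tau)=N\tau/2+N\log N$. We have $\Ree(\mathcal Nw,w)\le0$, and the operators $K_\phi\mathcal N$ and $\partial_\phi K_\phi$ are bounded. Therefore \eqref{lyap} shows that $\mathcal Q(\tau):=(Q_{\phi(\tau)}w,w)$ satisfies
$$
\mathcal Q'\ge2\alpha N^{-2}\gamma_0\mathcal Q+\big(\tfrac12\alpha N^{-2}\gamma_0-C\big)\|w\|^2,
$$
with $C$ independent of $\alpha$. For large $\alpha$ the last term is non-negative.

Choose $w(0)\in C_0^\infty(0,\infty)$ with $\mathcal Q(0)>0$. Since $m\ge2$, the velocity $W(1)$ belongs to $L^2(\R^2)$. With $\gamma_1=N^{-2}\gamma_0$ we obtain $\|\omega(t)\|\ge c_0t^{\gamma_1\alpha}$ for $t\ge1$. Finally, \eqref{en} gives
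$$
\int_t^{2t}\|\omega(s)\|^2\,ds\le C_\alpha\|W(t)\|^2 .
$$
Hence $\sigma(\alpha)\ge\gamma_1\alpha$, and the theorem is proved.
\end{proof}

\end{document}
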